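\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sm}{\mathsf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
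\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\title{Gaussian free field limits for Lipschitz and other monotone\\ random surfaces via Stein's method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real-valued nearest-neighbour random surfaces in dimension $d\geq2$ whose potential is even, non-decreasing on $[0,\infty)$ and of super-logarithmic growth. The potential may be non-convex, discontinuous, flat near the origin or infinite outside an interval, and the temperature is arbitrary. We prove that on the torus the covariance of the surface lies between two constant multiples of the Green function. We also prove that almost every ergodic component of any infinite-volume limit rescales to a Gaussian free field; for convex potentials the limit is itself ergodic. In particular, a uniformly random real Lipschitz function (the hammock model of Brascamp, Lieb and Lebowitz) has bounded variance when $d\geq3$, logarithmic variance when $d=2$, and a Gaussian scaling limit. The proof approximates a linear statistic by the divergence of a vector field tangent to a polytope of Lipschitz functions, and then applies Stein's method.
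\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A random surface with potential $V$ is a random function $\phi$ on a lattice, with density proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\sum_e V(\nabla_e\phi)\Big),
\end{equation}
where $e$ runs over the edges. A quadratic $V$ gives the discrete Gaussian free field (GFF). A long-standing conjecture states that a very wide class of potentials has fluctuations of the same size, and the continuum GFF as scaling limit; see \cite{BLL,Sheffield,Velenik}. When $V''$ is bounded above and below by positive constants, the variance bounds are due to Brascamp, Lieb and Lebowitz \cite{BLL}, and the scaling limit to Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS}. The standard test case outside this class goes back to \cite{BLL}. It is the \emph{hammock potential}, equal to $0$ on $[-1,1]$ and to $+\infty$ elsewhere, for which $\phi$ is a uniformly random Lipschitz function. Mi\l o\'s and Peled \cite{MP} proved that its variance is at least logarithmic on the two-dimensional torus. To our knowledge the matching upper bound, localisation for $d\geq3$ and the scaling limit on $\ZZ^d$ have remained open.

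Earlier upper bounds need curvature or strict growth of $V$. Magazinov and Peled \cite{MagP} treat convex potentials with $V''>0$ almost everywhere. Dario \cite{Dario} allows $V''$ to vanish on an interval, provided that it grows like a power at infinity. Sellke \cite{Sellke} proves localisation when $V'(t)\geq\min(\eps t,(1+\eps)/t)$ for $t>0$. Scaling limits are known for potentials with $V''\geq c>0$ \cite{AT}, for some perturbations of uniformly convex potentials \cite{CD,Hilger}, and for certain Gaussian mixtures \cite{BS}, including $V(t)=|t|$ \cite{AW}. They are also known for regular even potentials with $V'(t)\geq ct$ \cite{BCS}. None of these classes contains the hammock potential.

We settle both questions, at zero slope, for all even potentials that are non-decreasing on $[0,\infty)$ and grow faster than a logarithm. Theorem \ref{thm:variance} gives two-sided covariance bounds on the torus, and Theorem \ref{thm:gff} gives the scaling limit in infinite volume. We do not treat non-zero slopes or Dirichlet boundary conditions, and we obtain no rate of convergence.

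Our starting point is Rosa's approach to semiparametric Bernstein--von Mises theorems \cite{Rosa}. There, a functional is shown to be nearly Gaussian by exhibiting one vector field with two properties: its weighted divergence nearly cancels the functional, and the derivative of the functional along it is nearly constant. (For earlier uses of Stein's method with integration by parts, see \cite{Chatterjee,Ross}.) This criterion suits hard constraints, because it never requires the Hessian of the log-density. We write the surface as a mixture of uniform measures on polytopes, as in \cite{CAP}. The weighted divergence is then the ordinary one, and the interaction survives only as the requirement that the vector field be tangent to the boundary.

The main new ingredient is that tangency can replace uniform convexity. If $u=(u_x)$ is a tangent field and $x,y$ are neighbours, then $u_y-u_x$ vanishes wherever the constraint on the edge $xy$ is saturated. A Friedrichs inequality therefore bounds $u_y-u_x$ by derivatives of $u$ with respect to the heights. This fails where the surface is jammed, but such regions form small islands, on which we use a maximum principle. The resulting estimate, Proposition \ref{prop:coercive}, yields the variance bound directly and allows us to construct the field needed for Stein's method.

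Several other ideas are borrowed. The variational formula for the variance is a hard-wall form of the Helffer--Sj\"ostrand representation \cite{HS}, and its homogenisation follows the plan of \cite{NS}. Conditioning on auxiliary edge variables is the strategy of \cite{BS}. That fluctuations of the environment can make up for degenerate coefficients is exploited dynamically in \cite{MO,Dario}. Moving nearly saturated clusters rigidly, and controlling them by reflection positivity, comes from \cite{Richthammer,MP}.

Section \ref{sec:general} introduces tangent fields and proves an abstract central limit theorem. Section \ref{sec:applications} applies these results to the model \eqref{eq:model}. The geometric and percolation estimates are proved in the Appendix.

\section{General results}\label{sec:general}

\subsection{Tangent fields over Lipschitz polytopes}\label{sec:tangent}

Let $K\subset\RR^m$ be a bounded open convex polytope, equipped with the uniform probability measure. We write $D$ for the derivative, $\Div$ for the divergence and $|\cdot|$ for Euclidean and Hilbert--Schmidt norms. A field $v\in H^1(K;\RR^m)$ is \emph{tangent to $K$} if its normal component has zero trace on every facet.

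\begin{proposition}\label{prop:polytope}
Let $v$ be tangent to $K$ and let $G\in H^1(K)$. Then:
\begin{enumerate}
\item $\E[G\Div v]=-\E\inner{DG,v}$ and $\E[(\Div v)^2]=\E\Tr[(Dv)^2]\leq\E|Dv|^2$;
\item $\E|v|^2\leq2(\diam K)^2\,\E|Dv|^2$;
\item there is a field $u$ tangent to $K$ such that $\Var G=\E\inner{DG,u}=\E|Du|^2$.
\end{enumerate}
\end{proposition}

These facts are classical; we recall their proof in Section \ref{app:general}.

Fix $d\geq2$, and let $\GG$ be either $\ZZ^d$ or a torus $\TT_L=(\ZZ/L\ZZ)^d$. Edges are written $e=(x,y)$ with $y=x+\mathrm e_i$, and $\nabla_e\phi=\phi_y-\phi_x$. A \emph{configuration} consists of heights $\phi\in\RR^\GG$, modulo additive constants, and widths $r=(r_e)$, such that every \emph{slack}
\[
s_e:=r_e-|\nabla_e\phi|
\]
is positive. A function is \emph{local} if it depends on finitely many of the variables $(\nabla_e\phi,r_e)$. We write $\tau_x$ for the lattice shifts, $\partial_z=\partial/\partial\phi_z$ and $D=(\partial_z)_{z\in\GG}$.

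Let $S\subsetneq\GG$ be finite, with outer vertex boundary $\partial S$. If $r$ and the heights outside $S$ are frozen, the allowed values of $\phi|_S$ form a bounded open convex polytope $K_S$, called a \emph{slice}. A probability measure $\pi$ on configurations is \emph{Gibbs} if, for every such $S$, the conditional law of $\phi|_S$ given the frozen variables is uniform on $K_S$. The norm of $L^p(\pi)$ is denoted by $\norm{\cdot}_p$.

In infinite volume a vector field $u=(u_x)_{x\in\GG}$ may be defined only up to an additive constant. We therefore record the pair $\xi=\nabla u$, $\zeta_x=Du_x$.

\begin{definition}\label{def:tangent}
A \emph{tangent field} for a Gibbs measure $\pi$ is a pair $(\xi,\zeta)$, where $\xi=\nabla u$ is a random gradient with $\xi_e\in L^{3/2}(\pi)$ and $\zeta_x=(\zeta_{x,z})_z\in L^2(\pi;\ell^2(\GG))$, with the following property. For every edge $e=(x,y)$ and every $S$, on almost every slice $K_S$,
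\[
\xi_e\in H^1(K_S),\qquad \partial_z\xi_e=\zeta_{y,z}-\zeta_{x,z}\quad(z\in S),
\]
and $\xi_e$ has zero trace on each facet contained in $\{s_e=0\}$. Its \emph{energy} is $\EE(\zeta)=\sum_x\norm{\zeta_x}_2^2\in[0,\infty]$.
\end{definition}

The property in this definition is equivalent (see Section \ref{app:general}) to the identities
\begin{equation}\label{eq:weak}
\E[\xi_e\,\partial_zG]=-\E[(\zeta_{y,z}-\zeta_{x,z})\,G],\qquad e=(x,y),\quad z\in\GG.
\end{equation}
Here $G$ ranges over the local $C^1$ functions, bounded with bounded derivatives, that vanish whenever $\min\{s_{e'}:e'\ni z,\ e'\neq e\}$ is below some positive threshold. Consequently weak limits of tangent fields are tangent.

We now quantify how rarely the surface is jammed. Let $\CC_t(x)$ be the connected component of $x$ in the graph of edges with $s_e<t$. Given an integer $R$, cut each coordinate axis into intervals of between $R$ and $2R$ sites. On $\ZZ^d$ we use exactly $R$ sites, and on $\TT_L$ we assume $L\geq20R$. Products of these intervals are called \emph{blocks}, and they form a coarse copy of $\ZZ^d$ or of a torus. Let $Q^k$ be the union of the blocks at coarse $\ell^\infty$ distance at most $k$ from the block $Q$. We call $Q$ \emph{good} if
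\begin{itemize}
\item[(G1)] every path from $Q^1$ to the complement of $Q^2$ has total slack at least $3\sqrt R$, and
\item[(G2)] every edge meeting $Q^2$ has $r_e\leq\sqrt R$ and $s_e\geq \exp(-R)$.
\end{itemize}
Otherwise $Q$ is \emph{bad}. Let $\BB(Q)$ be the nearest-neighbour cluster of bad blocks containing $Q$; it is empty if $Q$ is good.

\begin{definition}\label{def:tame}
Put $\lambda=(8d^2)^{12}$. A shift-invariant Gibbs measure is \emph{tame}, with parameters $(R,\kappa,M)$, if
\[
\E\big[r_e^{12}\big]+\E\big[\lambda^{|\BB(Q)|}\big]+\E\big[2^{|\CC_\kappa(x)|}\big]\leq M\qquad\text{for all }e,Q,x.
\]
\end{definition}

The next estimate, proved in Section \ref{app:general}, is our substitute for uniform convexity.

\begin{proposition}\label{prop:coercive}
Let $\pi$ be tame. There are $C,c>0$, depending only on $d,R,M$, such that every tangent field and every edge $e=(x,y)$ satisfy
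\[
\norm{\xi_e}_{3/2}\leq C\sum_z\exp(-c\dist(x,z))\,\norm{\zeta_z}_2 .
\]
In particular, by Young's inequality, $\sum_e\norm{\xi_e}_{3/2}^2\leq C\,\EE(\zeta)$.
\end{proposition}

A deterministic function $H:\GG\to\RR$, viewed as a vector field, is not tangent in general. For a tame measure we can make it so by averaging over nearly saturated clusters:
\[
(\Sm H)_x:=\frac1\kappa\int_0^\kappa\frac1{|\CC_t(x)|}\sum_{y\in\CC_t(x)}H_y\,dt .
\]
Indeed, $(\Sm H)_x=(\Sm H)_y$ when the edge $(x,y)$ has zero slack. Moving $\phi_z$ by $\delta$ changes $2d$ slacks by at most $|\delta|$, so it alters the clusters only for $t$ in a set of measure at most $2d|\delta|$. Hence $(\Sm H)_x$ is Lipschitz on almost every slice. Almost surely its derivative in $\phi_z$ vanishes unless $z\in\CC_\kappa(x)$, and
\begin{equation}\label{eq:smoothing}
|D(\Sm H)_x|^2\leq(2d/\kappa)^2\,|\CC_\kappa(x)|\,\big(\osc_{\CC_\kappa(x)}H\big)^2,
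\end{equation}
where $\osc$ is the maximum minus the minimum. On $\ZZ^d$, applying $\Sm$ to the coordinate functions gives points $\Theta_x\in\RR^d$ such that
\begin{equation}\label{eq:theta}
\Theta_x=x+\Theta_0\circ\tau_x,\qquad|\Theta_x-x|\leq|\CC_\kappa(x)|,\qquad|D\Theta_x|^2\leq C|\CC_\kappa(x)|^3 .
\end{equation}

\subsection{Central limit theorems from Stein's method}\label{sec:stein}

In this section $\pi$ is a Gibbs measure on $\ZZ^d$. For $g\in C_c^\infty(\RR^d;\RR^d)$ and $\eps>0$, define
\[
g^\eps_{(x,x+\mathrm e_i)}=g_i(\eps x),\qquad X_\eps(g)=\eps^{d/2}\inner{g^\eps,\nabla\phi}.
\]
For a positive definite matrix $A$, set
\begin{equation}\label{eq:sigma}
\sigma_A^2(g)=\sup_{h\in C_c^\infty(\RR^d)}\int\big(2g\cdot\nabla h-\nabla h\cdot A\nabla h\big)=\int\frac{|k\cdot\hat g(k)|^2}{k\cdot Ak}\,\frac{dk}{(2\pi)^d}.
\end{equation}
We say that a law of $\nabla\phi$ \emph{rescales to the GFF with stiffness $A$} if, for every $g$, the variable $X_\eps(g)$ converges in law to $\NN(0,\sigma_A^2(g))$ and $\E[X_\eps(g)^2]\to\sigma_A^2(g)$ as $\eps\to0$. Joint convergence for several $g$ then follows by linearity.

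\paragraph{Heuristic derivation.} Consider a linear statistic $X=\inner{g,\nabla\phi}$ and a tangent field $v$. By Proposition \ref{prop:polytope}, the mean square of $X+\Div v$ is at most $\E X^2-2\E\inner{g,\nabla v}+\E|Dv|^2$. In finite volume, for centred $X$, the third item of that proposition shows that this bound can be made zero. So every field that nearly maximises $2\E\inner{g,\nabla v}-\E|Dv|^2$ has a divergence that nearly cancels $X$. On large scales we expect a near-maximiser to be a deterministic profile plus a microscopic correction. The derivative $\inner{g,\nabla v}$ of $X$ along such a field is nearly constant, so both requirements of \cite{Rosa} should be met.

\paragraph{Formal argument.} Let $g$ be a finitely supported function on the edges and $X=\inner{g,\nabla\phi}\in L^2(\pi)$. Let $v$ be a bounded random field that vanishes outside a deterministic finite set $S$ and is tangent to almost every slice $K_S$, with $\EE(Dv)<\infty$. Put $W=-\sum_{x\in S}\partial_xv_x$ and $\Gamma=\inner{g,\nabla v}$. Applying Proposition \ref{prop:polytope} on each slice gives, for every $F\in C^1(\RR)$ with bounded derivative,
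\[
\E[WF(X)]=\E[\Gamma F'(X)],\qquad\E[WX]=\E\Gamma,\qquad\E W^2\leq\EE(Dv).
\]
Let $\sigma>0$. For a $1$-Lipschitz function $\psi$, the Stein equation $\sigma^2F'(t)-tF(t)=\psi(t)-\int\psi\,d\NN(0,\sigma^2)$ has a solution with $|F|\leq2$ and $|F'|\leq1/\sigma$ (\cite[Lemma 2.5]{Ross}, after rescaling). For this solution,
\[
\E\psi(X)-\int\psi\,d\NN(0,\sigma^2)=\E[(\sigma^2-\Gamma)F'(X)]+\E[(W-X)F(X)].
\]
We obtain the following counterpart of \cite[Lemma 1]{Rosa}, in which $d_W$ is the $1$-Wasserstein distance.

\begin{lemma}\label{lem:stein}
With the above notation, $\mathcal R:=\E X^2-2\E\Gamma+\EE(Dv)\geq\E(X-W)^2\geq0$ and
\[
d_W\big(X,\NN(0,\sigma^2)\big)\leq\sigma^{-1}\E|\Gamma-\sigma^2|+2\sqrt{\mathcal R}.
\]
\end{lemma}

To make $\mathcal R$ small we need the variational upper bound on the variance to persist in infinite volume. We assume it here and verify it in Section \ref{sec:infinite}.

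\begin{theorem}\label{thm:general}
Let $\pi$ be a tame, shift-ergodic Gibbs measure on $\ZZ^d$. Suppose that, for every finitely supported $g$,
\begin{equation}\label{eq:V}
\E\inner{g,\nabla\phi}^2\leq\sup\big\{2\E\inner{g,\xi}-\EE(\zeta):(\xi,\zeta)\text{ a tangent field}\big\}.
\end{equation}
Then $\pi$ rescales to the GFF with some positive definite stiffness $A$.
\end{theorem}

\begin{proof}
\emph{Step 1: the stiffness.} The translate of a tangent field by $y\in\ZZ^d$ is the tangent field with components $\xi_{e+y}\circ\tau_{-y}$ and $\zeta_{x+y,z+y}\circ\tau_{-y}$. Call a tangent field \emph{stationary} if it equals all its translates, and define its \emph{slope} as $(\E\xi_{(0,\mathrm e_i)})_{i\leq d}$.

By Proposition \ref{prop:coercive}, stationary fields satisfy $\norm{\xi_e}_{3/2}\leq C\norm{\zeta_0}_2$. Together with \eqref{eq:weak}, this shows that they form a Hilbert space with norm $\norm{\zeta_0}_2$, on which the slope is a bounded linear map. This map is onto $\RR^d$, because by \eqref{eq:theta} the field $p\cdot\Theta$ is stationary with slope $p$. The field of minimal norm with slope $p$ is therefore linear in $p$. We write it as $(p\cdot\xi^*,p\cdot\zeta^*)$ and define the positive definite matrix $A$ by
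\[
p\cdot Ap=\norm{p\cdot\zeta_0^*}_2^2 .
\]

\emph{Step 2: upper bound on the variance.} Fix $g\in C_c^\infty(\RR^d;\RR^d)$ and write $X_\eps=X_\eps(g)$ and $\sigma=\sigma_A(g)$. We claim that
\begin{equation}\label{eq:limsup}
\limsup_{\eps\to0}\E X_\eps^2\leq\sigma^2 .
\end{equation}
By \eqref{eq:V} there are tangent fields $(\xi^\eps,\zeta^\eps)$ with
\begin{equation}\label{eq:nearopt}
0\leq\E X_\eps^2\leq\eps^d\big(2\E\inner{g^\eps,\xi^\eps}-\EE(\zeta^\eps)\big)+\eps .
\end{equation}
Proposition \ref{prop:coercive} gives $|\E\inner{g^\eps,\xi^\eps}|\leq C\eps^{-d/2}\EE(\zeta^\eps)^{1/2}$, and hence
\begin{equation}\label{eq:apriori}
\sum_e\norm{\xi^\eps_e}_{3/2}^2+\EE(\zeta^\eps)\leq C\eps^{-d}.
\end{equation}
Let $P^\eps:\RR^d\to\RR^d$ take the value $(\E\xi^\eps_{(x,x+\mathrm e_i)})_i$ on $\eps x+[0,\eps)^d$. These functions are bounded in $L^2$. Pass to a sequence that realises the upper limit in \eqref{eq:limsup} and along which $P^\eps$ converges weakly to some $P$. Since $\E\xi^\eps$ is a discrete gradient, $P$ is curl-free. It is therefore an $L^2$ limit of gradients of $C_c^\infty$ functions.

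Let $J\subset\RR^d$ be a half-open cube and $J_\eps=\ZZ^d\cap\eps^{-1}J$. Average the translates of $(\xi^\eps,\zeta^\eps)$ over $y\in J_\eps$. By \eqref{eq:apriori} and the Cauchy--Schwarz inequality, each component of this average is bounded in $L^{3/2}$, respectively in $L^2(\pi;\ell^2)$. A unit translation affects $O(\eps^{1-d})$ terms, so by the same argument it changes each component by $O(\eps^{1/2})$. Every weak limit point of the averages is thus a stationary tangent field, and its slope is the mean $P_J$ of $P$ over $J$. Convexity and weak lower semicontinuity of the norm give
\[
\liminf\ \eps^d\sum_{y\in J_\eps}\norm{\zeta^\eps_y}_2^2\geq|J|\,P_J\cdot AP_J .
\]
Sum over the cubes of a dyadic grid and let its mesh tend to zero. This yields $\liminf\eps^d\EE(\zeta^\eps)\geq\int P\cdot AP$. By \eqref{eq:nearopt}, the upper limit in \eqref{eq:limsup} is at most $\int(2g\cdot P-P\cdot AP)\leq\sigma^2$.

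\emph{Step 3: the vector field.} Fix $h\in C_c^\infty(\RR^d)$. Choose $b>0$ and a smooth function $\theta:\RR^d\to[0,1]$ that equals $1$ near the support of $h$ and is supported in the ball of radius $b/2$. Put $S=\{x\in\ZZ^d:|x|\leq b/\eps\}$. Define $\Psi_x\in\RR^d$ by $\nabla\Psi=\xi^*$ and $\sum_{x\in S}(\Psi_x-x)=0$. Then
\[
D\Psi_x=\zeta_x^*-\bar\zeta,\qquad\bar\zeta:=|S|^{-1}\sum_{y\in S}\zeta_y^* .
\]
We need two facts:
\begin{equation}\label{eq:sublinear}
\norm{\bar\zeta}_2\to0,\qquad\max_{x\in S}\ \eps\norm{\Psi_x-x}_1\to0\qquad(\eps\to0).
\end{equation}
The first holds because $|\E\inner{\zeta_0^*,\zeta_y^*}|\leq\sum_z\norm{\zeta^*_{0,z}}_2\norm{\zeta^*_{0,z-y}}_2$, which tends to zero as $|y|\to\infty$. For the second, let $\chi_x=\Psi_x-x$ and let $\chi^n_x$ be the average of $\chi$ over $x+[-n,n]^d$. The field $\nabla\chi$ is stationary and centred, and it does not depend on $\eps$. So $\norm{\chi_x-\chi_x^n}_1\leq Cn$, while $\delta_n:=\max_e\norm{\nabla_e\chi^n}_1\to0$ by the ergodic theorem. Therefore $\norm{\chi_x-\chi_y}_1\leq Cn+\delta_n\dist(x,y)$. Average over $y\in S$, multiply by $\eps$, and let $\eps\to0$ and then $n\to\infty$.

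Now set
\[
N=\sum_{y\notin S}\theta(\eps\Theta_y),\qquad\theta_x=\big(\theta(\eps\Theta_x)-N\big)_+,\qquad v_x=\eps^{-1}h(\eps\Psi_x)\,\theta_x .
\]
The term of $N$ indexed by $y$ vanishes unless $|\CC_\kappa(y)|\geq|y|/2$. By tameness and \eqref{eq:theta}, $\norm N_2+\norm{DN}_2\leq C\exp(-c/\eps)$. The field $v$ is bounded and vanishes outside $S$. Moreover $v_x$ is a Lipschitz function of $(\Psi_x,\Theta_x,N)$, the same function for every $x$, and both $\nabla_e\Psi$ and $\nabla_e\Theta$ have zero trace on the facets in $\{s_e=0\}$. Hence $v$ is tangent to almost every slice $K_S$. The chain rule gives
\[
\big|Dv_x-\theta_x\nabla h(\eps\Psi_x)\cdot(\zeta_x^*-\bar\zeta)\big|\leq|h(\eps\Psi_x)|\,\big(|\nabla\theta(\eps\Theta_x)|\,|D\Theta_x|+\eps^{-1}|DN|\big).
\]
By \eqref{eq:theta} and \eqref{eq:sublinear}, the three bounded quantities
\[
\theta_x\nabla h(\eps\Psi_x)-\nabla h(\eps x),\qquad h(\eps\Psi_x)\nabla\theta(\eps\Theta_x),\qquad\eps v_x-h(\eps x)
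\]
tend to zero in probability, uniformly in $x\in S$. The variables $|\zeta_x^*|^2$ and $|D\Theta_x|^2$ are integrable, with laws independent of $x$ and $\eps$. It follows that $\max_{x\in S}\norm{Dv_x-\nabla h(\eps x)\cdot\zeta_x^*}_2\to0$. Using a summation by parts for the second limit, we obtain
\begin{equation}\label{eq:recovery}
\eps^d\EE(Dv)\to\int\nabla h\cdot A\nabla h,\qquad\eps^d\inner{g^\eps,\nabla v}\to\int g\cdot\nabla h\quad\text{in }L^1(\pi).
\end{equation}

\emph{Step 4: conclusion.} If $\sigma=0$, then \eqref{eq:limsup} suffices. Otherwise apply Lemma \ref{lem:stein} to $X_\eps$ and the field $\eps^{d/2}v$. The inequality $\mathcal R\geq0$ and \eqref{eq:recovery}, optimised over $h$, give $\liminf\E X_\eps^2\geq\sigma^2$. By \eqref{eq:limsup} and \eqref{eq:recovery} we also have
\[
\limsup_{\eps\to0}d_W\big(X_\eps,\NN(0,\sigma^2)\big)\leq\frac1\sigma\Big|\int g\cdot\nabla h-\sigma^2\Big|+2\Big(\sigma^2-\int\big(2g\cdot\nabla h-\nabla h\cdot A\nabla h\big)\Big)^{1/2}.
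\]
Along a maximising sequence in \eqref{eq:sigma}, both $\int g\cdot\nabla h$ and $\int\nabla h\cdot A\nabla h$ tend to $\sigma^2$. The right-hand side then tends to zero.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Covariance bounds on the torus}\label{sec:torus}

\begin{assumption}\label{ass:V}
The potential $V:\RR\to(-\infty,+\infty]$ is even, finite near $0$ and non-decreasing on $[0,\infty)$, and $V(t)/\log t\to\infty$ as $t\to\infty$.
\end{assumption}

This covers every non-constant even convex potential that is finite near $0$, such as the hammock potential and $(|t|-1)_+$. It also covers $|t|^p$ for every $p>0$, and staircase potentials. It is preserved when $V$ is multiplied by any inverse temperature.

For even $L\geq4$, let $\mu_L$ be the law \eqref{eq:model} on functions on $\TT_L$ modulo constants. Normalise $V(0+)=0$. There is then a probability measure $\rho$ on $(0,\infty)$, with finite moments of all orders, such that $\exp(-V(t))=\rho((|t|,\infty))$ for almost every $t$. Thus $\mu_L$ is the height marginal of
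\begin{equation}\label{eq:joint}
\pi_L(d\phi,dr)=Z_L^{-1}\prod_e\one\{|\nabla_e\phi|<r_e\}\,\rho(dr_e)\prod_{x\neq0}d\phi_x,\qquad\phi_0=0 .
\end{equation}
This measure is shift-invariant and Gibbs. For the hammock potential, $r\equiv1$. The next lemma is proved in Section \ref{app:applications}.

\begin{lemma}\label{lem:tame}
Under Assumption \ref{ass:V}, every moment of $r_e$ under $\pi_L$ is bounded uniformly in $L$. There are $R,\kappa,M$, depending only on $d$ and $V$, such that every $\pi_L$ with $L\geq20R$, and every local weak limit point of $(\pi_L)$, is tame with these parameters. Under these measures $\CC_\kappa(x)=\{x\}$ with probability at least $1/2$.
\end{lemma}

\begin{theorem}\label{thm:variance}
Let $d\geq2$ and let $V$ satisfy Assumption \ref{ass:V}. There are $C,c>0$ such that, for every even $L\geq4$ and every $f:\TT_L\to\RR$ with $\sum_xf_x=0$,
\[
c\,\inner{f,(-\Delta)^{-1}f}\leq\Var_{\mu_L}\inner{f,\phi}\leq C\,\inner{f,(-\Delta)^{-1}f},
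\]
where $\Delta$ is the graph Laplacian. In particular, uniformly in $L$ and in $x\neq y$,
\[
\Var_{\mu_L}(\phi_x-\phi_y)\asymp\begin{cases}\log(1+\dist(x,y)),&d=2,\\ 1,&d\geq3.\end{cases}
\]
\end{theorem}

The new part is the upper bound; the logarithmic lower bound for $d=2$ is the subject of \cite{MP}. Compared with the variance bounds on the torus in \cite{MagP,Dario}, we need no convexity and no condition on $V''$. Compared with \cite{Sellke}, we need no lower bound on $V'$, although that work also covers general graphs and some potentials of logarithmic growth, which we do not.

\begin{proof}
We may assume $L\geq20R$, since each of the finitely many smaller tori has a finite, non-degenerate covariance. Represent $\phi$ by a function with zero sum. Given $r$, it is uniform on a centrally symmetric polytope $K(r)$ in the zero-sum subspace. A facet of $K(r)$ contained in $\{s_e=0\}$, with $e=(x,y)$, has normal $\delta_y-\delta_x$.

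Let $G\in L^2(\pi_L)$ be a $C^1$ function of the variables $(\nabla_e\phi,r_e)$, and let $G_e$ be its partial derivative in $\nabla_e\phi$, assumed bounded. For each $r$, Proposition \ref{prop:polytope}(3) provides a field $u$ tangent to $K(r)$. With $\xi=\nabla u$ and $\zeta_x=Du_x$, it satisfies
\begin{equation}\label{eq:HS}
\Var(G\mid r)=\E\Big[\sum_eG_e\,\xi_e\Bigm|r\Big]=\E\Big[\sum_x|\zeta_x|^2\Bigm|r\Big].
\end{equation}
The pair $(\xi,\zeta)$ is a tangent field. Indeed, \eqref{eq:weak} follows from the Gauss--Green formula on $K(r)$. The integrability $\xi_e\in L^{3/2}$ follows from Proposition \ref{prop:polytope}(2), H\"older's inequality and the moment bounds on $r$.

Taking expectations in \eqref{eq:HS} and using Proposition \ref{prop:coercive}, we find
\[
\EE(\zeta)=\E\Var(G\mid r)\leq\sum_e\norm{G_e}_3\norm{\xi_e}_{3/2}\leq C\Big(\sum_e\norm{G_e}_3^2\Big)^{1/2}\EE(\zeta)^{1/2}.
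\]
Hence
\begin{equation}\label{eq:poincare}
\E\Var(G\mid r)\leq C\sum_e\norm{G_e}_3^2 .
\end{equation}
For $G=\inner{g,\nabla\phi}$, central symmetry gives $\E[G\mid r]=0$, so that
\begin{equation}\label{eq:domination}
\E\inner{g,\nabla\phi}^2\leq C|g|^2 .
\end{equation}
Let $H=(-\Delta)^{-1}f$, with zero sum. Then $\inner{f,\phi}=\inner{\nabla H,\nabla\phi}$ and $|\nabla H|^2=\inner{f,(-\Delta)^{-1}f}$. Taking $g=\nabla H$ proves the upper bound.

For the lower bound we use the field $v=\Sm H$, which has zero sum and is tangent to $K(r)$. On a connected set $\CC$ we have $(\osc_\CC H)^2\leq|\CC|\sum_{e\subset\CC}|\nabla_eH|^2$. So \eqref{eq:smoothing} gives
\[
\EE(Dv)\leq C\sum_{e=(x,y)}\E\big[|\CC_\kappa(x)|^3\big]\,|\nabla_eH|^2\leq C|\nabla H|^2 .
\]
The operator $\Sm$ is an average of orthogonal projections. Each of them dominates the coordinate projection onto the sites with $\CC_\kappa(x)=\{x\}$. Hence $\E\Sm\succeq\frac12I$, and $\E\Sm$ commutes with $\Delta$ by shift invariance. Proposition \ref{prop:polytope}(1) now yields
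\[
\tfrac12|\nabla H|^2\leq\E\inner{f,v}=-\E[\inner{f,\phi}\Div v]\leq C|\nabla H|\,\norm{\inner{f,\phi}}_2 ,
\]
which is the lower bound. The last assertion is the case $f=\delta_x-\delta_y$, combined with the standard estimates for effective resistances on the torus.
\end{proof}

\subsection{Scaling limits in infinite volume}\label{sec:infinite}

By \eqref{eq:domination}, the laws of $\nabla\phi$ under $\mu_L$ are tight in the product topology. Their limit points as $L\to\infty$ are the infinite-volume states with periodic boundary conditions.

\begin{theorem}\label{thm:gff}
Let $d\geq2$, let $V$ satisfy Assumption \ref{ass:V}, and let $\mu$ be any limit point of $(\mu_L)$. Then:
\begin{enumerate}
\item almost every shift-ergodic component of $\mu$ rescales to the GFF with a positive definite stiffness, which may depend on the component;
\item if $V$ is convex, and in particular for the hammock potential, then $\mu$ is ergodic and rescales to the GFF with stiffness $aI$ for some $a\in(0,\infty)$.
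\end{enumerate}
\end{theorem}

The second item extends the Naddaf--Spencer theorem, at zero slope, from uniformly convex potentials to all non-constant even convex potentials that are finite near $0$. The first is stated for components because several ergodic states of zero slope can coexist under Assumption \ref{ass:V}, as shown by Biskup and Koteck\'y \cite{BK}.

\begin{proof}
1. By Lemma \ref{lem:tame} we may pass to a subsequence along which $\pi_L$ converges to a tame measure $\pi$ with marginal $\mu$. Let $\II$ be the shift-invariant $\sigma$-field. Up to null sets, $\II$ is measurable with respect to the variables outside any finite set. So almost every ergodic component of $\pi$ is Gibbs \cite[Chapter 14]{Georgii}. Almost every component is also tame, with its own $M$, because the expectations in Definition \ref{def:tame} are finite under $\pi$. The marginals of these components form the ergodic decomposition of $\mu$. By Theorem \ref{thm:general}, it remains to prove \eqref{eq:V} for almost every component.

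Fix a finitely supported $g$ and let $X=\inner{g,\nabla\phi}$. Let $(\xi^L,\zeta^L)$ be the tangent field for $\pi_L$ given by \eqref{eq:HS} with $G=X$. By \eqref{eq:domination} and Proposition \ref{prop:coercive}, its energy and the norms $\norm{\xi_e^L}_{3/2}$ are bounded uniformly in $L$. Take a subsequential limit in law of $(\nabla\phi,r,\xi^L,\zeta^L)$ in the product topology. Let $(\xi,\zeta)$ be the conditional expectation of its last two entries given the first two. By uniform integrability,
\[
\E_{\pi_L}[\xi_e^LG]\to\E_\pi[\xi_eG],\qquad\E_{\pi_L}[\zeta^L_{x,z}G]\to\E_\pi[\zeta_{x,z}G]
\]
for every bounded continuous local $G$. So \eqref{eq:weak} passes to the limit. By the inequalities of Fatou and Jensen, $(\xi,\zeta)$ is a tangent field for $\pi$ with finite energy. Definition \ref{def:tangent} involves only integrability and almost sure properties of slices, so $(\xi,\zeta)$ is also tangent for almost every component.

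Let $Z=(Z_{x,z})$ be an array of bounded continuous local functions, all but finitely many of them zero. Put
\[
Y^L=X^2-2\inner{g,\xi^L}+2\inner{\zeta^L,Z}-|Z|^2 ,
\]
and define $Y$ in the same way from $(\xi,\zeta)$. The variables $Y^L$ are bounded in $L^{3/2}$. Since $2\inner{\zeta^L,Z}-|Z|^2\leq|\zeta^L|^2$, identity \eqref{eq:HS} gives $\E_{\pi_L}[Y^L\mid r]\leq0$.

Next take local $C^1$ functions $F_1,\dots,F_k$ and a non-negative $\psi\in C^1(\RR^k)$, all bounded with bounded derivatives. Let $G_n$ be $\psi$ evaluated at the averages of $F_j\circ\tau_x$ over $x\in[-n,n]^d$. It has $O(n^d)$ non-zero partial derivatives, each of size $O(n^{-d})$. Since $G_n$ is bounded, \eqref{eq:poincare} gives, for large $L$,
\[
\E_{\pi_L}[G_nY^L]\leq\norm{G_n-\E_{\pi_L}[G_n\mid r]}_3\,\norm{Y^L}_{3/2}\leq Cn^{-d/3}.
\]
Let $L\to\infty$ and then $n\to\infty$. By the ergodic theorem,
\[
\E_\pi\big[\psi\big(\E_\pi[F_1\mid\II],\dots,\E_\pi[F_k\mid\II]\big)\,Y\big]\leq0 .
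\]
The variables $\E_\pi[F_j\mid\II]$, over all choices of $F_j$, generate $\II$ up to null sets. Hence $\E_\pi[Y\mid\II]\leq0$. Letting $Z\to\zeta$ in $L^2$ gives
\[
\E_\pi[X^2\mid\II]\leq\E_\pi\Big[2\inner{g,\xi}-\sum_x|\zeta_x|^2\Bigm|\II\Big].
\]
Almost every component therefore satisfies \eqref{eq:V} for all $g$ with rational entries. Both sides of \eqref{eq:V} are squares of finite seminorms in $g$, the right side by Proposition \ref{prop:coercive}. The inequality thus extends to every finitely supported $g$.

2. We use Klartag's theorem \cite{Klartag}: a log-concave probability measure on $\RR^m$, $m\geq2$, with covariance $\Sigma$ has Poincar\'e constant at most $C\norm\Sigma_{\mathrm{op}}\log m$. If $V$ is convex, the law under $\mu_L$ of the gradients in a box is log-concave by Pr\'ekopa's theorem. Its covariance has bounded operator norm by \eqref{eq:domination}. The average over $[-n,n]^d$ of the shifts of a bounded Lipschitz local function of $\nabla\phi$ has Lipschitz constant $O(n^{-d/2})$. Its variance is therefore $O(n^{-d}\log n)$ under $\mu_L$ for large $L$, and hence under $\mu$. So $\mu$ is ergodic, and the first item applies to $\mu$ itself.

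Finally, $\mu$ is invariant under permutations and reflections of the coordinates. The limiting variances \eqref{eq:sigma} determine $A$, so $A$ has the same invariance and is a multiple of the identity.
\end{proof}

\section{AI disclosure}

This paper, including its proofs, was written by an AI model. It has not been refereed or formally verified.

\section{Appendix}

\subsection{Proofs of Section \ref{sec:general}}\label{app:general}

\begin{proof}[Proof of Proposition \ref{prop:polytope}]
1. The first identity is the Gauss--Green formula. For a smooth tangent field,
\[
(\Div v)^2-\Tr[(Dv)^2]=\Div\big(v\Div v-(v\cdot D)v\big).
\]
On a facet with normal $\nu$, the normal component of the field on the right is $(v\cdot\nu)\Div v-(v\cdot D)(v\cdot\nu)$. This vanishes, because $v\cdot\nu=0$ on the facet and $v\cdot D$ is a tangential derivative there. This proves the second identity for smooth tangent fields.

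Such fields are dense in $H^1$ among tangent fields, by three approximations. First, the truncation $v\mapsto v\min(1,n/|v|)$ preserves tangency and reduces the claim to bounded $v$. Second, the faces of codimension at least two have zero $H^1$ capacity, so after multiplying by a scalar cutoff we may assume that $v$ vanishes near them. Third, a partition of unity reduces the problem to a half-space. There we extend the normal component oddly and the other components evenly, and we mollify.

2. The Payne--Weinberger inequality for convex domains \cite{Bebendorf} gives $\E|v-\E v|^2\leq(\diam K)^2\,\E|Dv|^2$. Now apply item 1 to an affine function $G$ that has unit gradient and vanishes somewhere in $K$. This gives $|\E v|^2\leq(\diam K)^2\,\E|Dv|^2$.

3. On a bounded convex domain, the weak solution $F$ of the Neumann problem $-\Div DF=G-\E G$ lies in $H^2$, and its normal derivative has zero trace \cite[Theorem 3.2.1.3]{Grisvard}. So $u=DF$ is tangent and $Du$ is symmetric. Item 1 gives both identities. The field $u$ is the $L^2$ limit of its polynomial Galerkin approximations, so it depends measurably on $G$ and on the parameters of $K$.
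\end{proof}

\begin{proof}[Equivalence of Definition \ref{def:tangent} and \eqref{eq:weak}]
Given the definition, integrate by parts on the interval $K_{\{z\}}$. At each endpoint either $G$ or $\xi_e$ vanishes, which gives \eqref{eq:weak}.

Conversely, assume \eqref{eq:weak} and fix $S$. Multiplying $G$ by local functions of the frozen variables shows that \eqref{eq:weak} holds on almost every slice $K_S$, for all $z\in S$ and a countable dense family of test functions. Test functions supported inside $K_S$ identify the weak derivatives of $\xi_e$. These are square integrable, so $\xi_e\in H^1(K_S)$ by the Poincar\'e inequality. Now take $z\in e\cap S$. The Gauss--Green formula shows that the trace of $\xi_e$ vanishes at almost every point of a facet at which $e$ is the only saturated edge. Almost surely these points have full measure in each facet contained in $\{s_e=0\}$. Indeed, two edges can define the same facet only if some frozen height difference takes one of finitely many values determined by $r$, and this has probability zero.
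\end{proof}

We prove Proposition \ref{prop:coercive} through two lemmas. In both, $\pi$ is Gibbs and $(\xi,\zeta)$ is a tangent field with $\xi=\nabla u$. All expressions involve only differences of values of $u$.

\begin{lemma}\label{lem:good}
There is $C=C(d,R)$ such that, for every block $Q$,
\[
\E\big[\one\{Q\text{ is good}\}\,(\osc_{Q^1}u)^2\big]\leq C\sum_{z\in Q^2}\norm{\zeta_z}_2^2 .
\]
\end{lemma}

\begin{proof}
Put $U=Q^2$. Up to adding a constant to all heights, the slice $K_U=K(\beta)$ is determined by a finite-dimensional parameter $\beta$. It consists of the widths of the edges meeting $U$ and the height differences on $\partial U$. Conditions (G1) and (G2) define a compact set of values of $(\nabla_e\phi,r_e)_{e\cap U\neq\emptyset}$. The corresponding parameters $\beta$ therefore form a compact set $\mathcal P$.

Fix $\beta_0\in\mathcal P$ and a good configuration $(\phi,r)$ with this parameter. Let $\mathcal G$ be the graph on $U$ formed by the edges $e\subset U$ for which $\{s_e=0\}$ contains a facet of $K(\beta_0)$. We claim that $Q^1$ lies in a single component of $\mathcal G$.

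A full-dimensional closed polytope is the intersection of the half-spaces given by its facets. Here each facet either comes from an edge of $\mathcal G$ or bounds a single coordinate. So $\overline{K(\beta_0)}$ is a Cartesian product over the components of $\mathcal G$. Suppose that an edge $e$ joins two sites $x,y\in Q^1$ in different components. Let $\dist_s$ be the path distance with the slacks of $\phi$ as edge lengths, and put
\[
\phi'=\phi+\big(3\sqrt R-\dist_s(x,\cdot)\big)_+ .
\]
Then $|\nabla\phi'|\leq|\nabla\phi|+s=r$ on every edge, and $\phi'=\phi$ outside $U$ by (G1). Thus $\phi'\in\overline{K(\beta_0)}$. By the product structure, the function equal to $\phi'$ on the component of $x$ and to $\phi$ elsewhere also lies in $\overline{K(\beta_0)}$. But (G2) gives $\phi'_x-\phi_y\geq3\sqrt R-r_e>r_e$, a contradiction. This proves the claim.

For each $e\in\mathcal G$, choose a point in the relative interior of a corresponding facet. All other constraints are strict at this point, because no other edge defines a parallel hyperplane. Hence, for all $\beta$ near $\beta_0$, the polytope $K(\beta)$ contains a half-ball $B$ of fixed radius whose flat side lies in a facet contained in $\{s_e=0\}$. Let $w\in H^1(K(\beta))$ have zero trace on that facet, and let $\bar w$ be its mean on $K(\beta)$. The Friedrichs inequality on $B$ and the Poincar\'e inequality on $K(\beta)$ give
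\[
\norm w_{L^2(B)}+\norm{w-\bar w}_{L^2(K(\beta))}\leq C\norm{Dw}_{L^2(K(\beta))}.
\]
This also bounds $|\bar w|$. So $\norm w_{L^2(K(\beta))}\leq C\norm{Dw}_{L^2(K(\beta))}$, uniformly for $\beta$ near $\beta_0$.

Apply this to $w=\xi_e$ for each $e\in\mathcal G$. By the claim, $\osc_{Q^1}u\leq\sum_{e\in\mathcal G}|\xi_e|$. Hence, on almost every slice with parameter near $\beta_0$,
\[
\int_{K_U}(\osc_{Q^1}u)^2\leq C\int_{K_U}\sum_{z\in U}|\zeta_z|^2 .
\]
By compactness one constant serves for all of $\mathcal P$, and there are only finitely many shapes of $(Q^1,Q^2)$. Since $\{Q\text{ is good}\}\subset\{\beta\in\mathcal P\}$, the Gibbs property gives the result.
\end{proof}

The constant in Lemma \ref{lem:good} is not explicit, so we use that lemma at one fixed scale. Larger regions are handled by the following maximum principle, whose constant is polynomial.

\begin{lemma}\label{lem:max}
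For finite non-empty $S\subsetneq\GG$, put $\bar S=S\cup\partial S$ and $\ell_S=\sum_{e\cap S\neq\emptyset}r_e$. There is a random variable $T_S\geq0$ such that
\[
\osc_{\bar S}u\leq\osc_{\partial S}u+\ell_ST_S,\qquad\norm{T_S}_2\leq12\,|S|\sum_{z\in\bar S}\norm{\zeta_z}_2 .
\]
\end{lemma}

\begin{proof}
For $x\in\bar S$ let $v^+_x=(u_x-\max_{\partial S}u)_+$ and $v^-_x=(\min_{\partial S}u-u_x)_+$. These are Lipschitz functions of finitely many $\xi_e$. They vanish on $\partial S$ and satisfy $|\nabla_ev^\pm|\leq|\xi_e|$. Hence $v^\pm|_S$ is tangent to almost every slice $K_S$. On such a slice $|Dv_x^\pm|\leq2\max_{z\in\bar S}|\zeta_z|$.

Each coordinate of $K_S$ ranges over an interval of length at most $2\ell_S$, so $(\diam K_S)^2\leq4|S|\ell_S^2$. Since $\ell_S$ is constant on slices, Proposition \ref{prop:polytope}(2) gives
\[
\E\big[\ell_S^{-2}|v^\pm|^2\big]\leq32\,|S|^2\sum_{z\in\bar S}\norm{\zeta_z}_2^2 .
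\]
Take $T_S=(|v^+|+|v^-|)/\ell_S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coercive}]
Let $e=(x,y)$ and let $Q$ be the block containing $x$. On the event that $Q$ is good, Lemma \ref{lem:good} bounds $\xi_e$. Otherwise $\BB(Q)=\mathcal A$ for some finite connected set $\mathcal A$ of $n\geq1$ blocks containing $Q$. For each $n$ there are at most $(2d)^{2n}$ such sets. To each of them we attach a deterministic set $S=S(\mathcal A)$ with $x,y\in\bar S$.

Suppose first that $\GG=\ZZ^d$, or that $\GG=\TT_L$ and $n\leq L/(10R)$. In the latter case $\mathcal A$ and its neighbours lie in a coarse box that does not wrap around the torus, so we may regard them as subsets of $\ZZ^d$. Let $S$ be the union of the blocks of $\mathcal A$ and of the finite components of its complement. Then $\partial S$ is covered by the \emph{exterior boundary} of $\mathcal A$, that is, the blocks adjacent to $\mathcal A$ in the infinite component of its complement. The exterior boundary of a finite connected subset of $\ZZ^d$, $d\geq2$, is connected for $\ell^\infty$ adjacency \cite{Timar}. On $\{\BB(Q)=\mathcal A\}$ all its blocks are good, so on this event
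\[
\osc_{\partial S}u\leq\sum_{\tilde Q}\one\{\tilde Q\text{ is good}\}\osc_{\tilde Q^1}u ,
\]
where $\tilde Q$ runs over the at most $2dn$ blocks of the exterior boundary.

If instead $\GG=\TT_L$ and $n>L/(10R)$, take $S=\TT_L\setminus\{x\}$. Then $\osc_{\partial S}u=0$.

In both cases every site involved lies within distance $Cn$ of $x$. In particular $|S|\leq Cn^d$ and $\norm{\ell_S}_{12}\leq Cn^d$. We combine Lemmas \ref{lem:good} and \ref{lem:max} with H\"older's inequality, using $\frac23=\frac12+\frac1{12}+\frac1{12}$, to obtain
\[
\norm{\one\{\BB(Q)=\mathcal A\}\,\xi_e}_{3/2}\leq Cn^{2d}\,\pi(\BB(Q)=\mathcal A)^{1/12}\sum_{\dist(x,z)\leq Cn}\norm{\zeta_z}_2 .
\]
Tameness gives $\pi(\BB(Q)=\mathcal A)^{1/12}\leq M^{1/12}(8d^2)^{-n}$. Summing over $\mathcal A$, and adding the contribution of the event that $Q$ is good, we get
\[
\norm{\xi_e}_{3/2}\leq C\sum_{n\geq1}n^{2d}\,2^{-n}\sum_{\dist(x,z)\leq Cn}\norm{\zeta_z}_2 .
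\]
Exchanging the two sums gives the stated bound.
\end{proof}

\subsection{Proofs of Section \ref{sec:applications}}\label{app:applications}

\begin{proof}[Proof of Lemma \ref{lem:tame}]
\emph{A product bound.} For an open set $B\subset\RR^2$, put
\[
m(B)=\iint\one\{|t|<r,\ (r-|t|,r)\in B\}\,dt\,\rho(dr),\qquad m_0=m(\RR^2)<\infty .
\]
Following the argument of \cite{MP}, we show that there are $C,c>0$, depending only on $d$ and $V$, such that
\begin{equation}\label{eq:product}
\pi_L\big((s_e,r_e)\in B\text{ for all }e\in F\big)\leq\big(Cm(B)^c\big)^{|F|}
\end{equation}
for every set of edges $F$.

Consider a reflection of $\TT_L$ through coordinate hyperplanes of sites. We may pin $\phi$ at a fixed site of the reflection. Given the heights and widths in the fixed hyperplanes, the two halves of the torus are independent under \eqref{eq:joint}, and their laws are mirror images. So $\pi_L$ is reflection positive, and the chessboard estimate \cite{FILS}, \cite[Theorem 5.8]{Biskup} applies. It states that if the events $E_j$ are determined by the edges of distinct unit cubes, then
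\[
\pi_L\Big(\bigcap_jE_j\Big)\leq\prod_j\pi_L\big(\text{all }L^d\text{ reflected copies of }E_j\text{ occur}\big)^{1/L^d}.
\]
At least $|F|/d$ edges of $F$ have a common direction. We assign each such edge $(x,y)$ to the cube $x+\{0,1\}^d$; these cubes are distinct.

The reflected copies of one edge form $(L/2)^{d-1}$ disjoint parallel cycles of length $L$. Delete one edge from each cycle and extend the rest to a spanning tree. This tree contains at least $2^{-d}L^d$ of the copies. In \eqref{eq:joint}, drop the constraints off the tree and integrate over the tree gradients. The probability that $(s_e,r_e)\in B$ on every copy is then at most
\[
Z_L^{-1}\,m_0^{L^d-1}\,(m(B)/m_0)^{2^{-d}L^d}.
\]
Choose $t_0>0$ with $V(t_0)<\infty$. Restricting all heights to $[0,t_0]$ gives $Z_L\geq t_0^{L^d-1}\exp(-dL^dV(t_0))$. Each factor in the chessboard estimate is therefore at most $\min(1,Cm(B)^{2^{-d}})$, which proves \eqref{eq:product}.

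We use \eqref{eq:product} together with
\begin{equation}\label{eq:masses}
m(\{s<t\})\leq2t,\qquad m(\{r>t\})=2\int_{(t,\infty)}r\,\rho(dr)\leq C_kt^{-k}\quad\text{for every }k .
\end{equation}
The second bound shows that all moments of $r_e$ are bounded uniformly in $L$. Since $|\nabla_e\phi|<r_e$, the sequence $(\pi_L)$ is tight.

\emph{Limit points.} Since $B$ is open, \eqref{eq:product} also holds for every limit point $\pi$. In particular all slacks are positive $\pi$-almost surely. At such a configuration every slice has non-empty interior. The average over $K_S$ of a bounded continuous local function is then continuous at that configuration, and it is again local. The Gibbs property therefore passes to the limit, as does shift invariance. The remaining estimates use only \eqref{eq:product}, so they hold for both $\pi_L$ and $\pi$.

\emph{Clusters of small slack.} If $|\CC_\kappa(x)|>n$, there is a tree of $n$ edges containing $x$ on which all slacks are below $\kappa$. There are at most $(2d)^{2n}$ such trees, so this has probability at most $(C\kappa^c)^n$. For small $\kappa$ this gives both assertions about $\CC_\kappa(x)$.

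\emph{Clusters of bad blocks.} If (G1) fails for $Q$, some self-avoiding path of $R$ edges starting in $Q^1$ has total slack less than $3\sqrt R$. At least $R/2$ of its edges then have slack less than $6/\sqrt R$. There are at most $CR^d(4d)^R$ choices of the path and of this subset of its edges. If (G2) fails, one of at most $CR^d$ edges has $r_e>\sqrt R$ or $s_e<\exp(-R)$. In both cases the edges involved meet $Q^2$.

By \eqref{eq:product} and \eqref{eq:masses}, the union bounds for these two kinds of failure are at most
\[
\delta_R:=CR^d(4d)^R(CR^{-c/2})^{R/2}+CR^d\,m\big(\{r>\sqrt R\}\cup\{s<\exp(-R)\}\big)^c ,
\]
and $\delta_R\to0$ as $R\to\infty$. Blocks at coarse $\ell^\infty$ distance at least $6$ from each other involve disjoint sets of edges. So, again by \eqref{eq:product}, the probability that $k$ given blocks at such distances all fail a given one of the two conditions is at most $\delta_R^k$.

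Any $n$ blocks contain a subfamily of at least $11^{-d}n$ blocks at such distances. If they are all bad, at least half of this subfamily fails the same condition. Hence $n$ given blocks are all bad with probability at most $2^{n+1}\delta_R^{11^{-d}n/2}$. It follows that
\[
\pi\big(|\BB(Q)|\geq n\big)\leq(2d)^{2n}\,2^{n+1}\,\delta_R^{11^{-d}n/2},
\]
and likewise for $\pi_L$. For large $R$ the right-hand side is at most $(2\lambda)^{-n}$ for all $n\geq1$. This bounds $\E[\lambda^{|\BB(Q)|}]$ and completes the proof.
\end{proof}

\end{document}
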